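\documentclass[12pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb, amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\bfr}{\mathfrak{b}}
\newcommand{\cf}{\mathfrak{c}}
\newcommand{\Af}{\mathfrak{A}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\sgn}{\mathrm{sgn}}
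\newcommand{\one}{\mathbf{1}}
\newcommand{\tc}{\tilde{c}}
\newcommand{\tvartheta}{\tilde{\vartheta}}

\begin{document}
\title[Harmonic Eisenstein series over totally real fields]{Harmonic Eisenstein Series of Weight One over Totally Real Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given a totally real field and one of its real places, we construct a preimage of each of Hecke's weight one Eisenstein series under the $\xi$-operator at this place, and compute its Fourier expansion modulo logarithms of units. The constant term is expressed by Barnes' multiple gamma functions. As an application, we prove Yoshida's conjecture on CM periods for all quadratic CM extensions.
\end{abstract}

\section{Introduction}
Eisenstein series of weight one lie at the center of symmetry of their analytic family, and their first order deformations carry much arithmetic. Hecke \cite{Hecke} obtained these series by integrating the theta kernel of an isotropic lattice of signature $(1,1)$. In \cite{Li}, Li constructed preimages of Hecke's series under the operator $\xi$ of Bruinier and Funke \cite{BF}. They are harmonic Maass forms of weight one. The non-constant coefficients of their holomorphic parts are logarithms of rational numbers, and the constant term involves $\log\Gamma$. With the work of Kudla, Rapoport and Yang \cite{KRY} in mind, Li expected these numbers to have a meaning in arithmetic geometry.

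Over $\Qb$, the picture has since been filled in. Herrero and von Pippich \cite{HP} treated Eisenstein series of any integral weight, level and character. Preimages of dihedral cusp forms of weight one were studied by Duke and Li \cite{DL}, Ehlen \cite{Ehlen}, and Charollois and Li \cite{CL}.

Over a totally real field $F$ of degree $d$, there is an operator $\xi_j$ for each real place. Differentiating an Eisenstein series in its spectral parameter, as in \cite{GZ}, gives a function that is non-holomorphic in all variables at once, and only logarithms of norms appear in its coefficients. For $d>1$, the units obstruct the existence of a smooth preimage at a single place (Remark \ref{rmk:poles}). In other settings, Bruinier \cite{Bruinier} avoided the Koecher principle by giving up modularity, and Westerholt-Raum \cite{WR} by allowing poles. We take the second route.

Let $\vartheta$ be Hecke's series attached to a Schwartz function $\phi$ on $F^2$, taken anti-holomorphic in the first variable. Our main result, Theorem \ref{thm:main}, gives a function $\tvartheta$ of parallel weight one with
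$$
\xi_1\tvartheta=\overline{\vartheta},\qquad \xi_2\tvartheta=\dots=\xi_d\tvartheta=0 .
$$
Its poles lie on the divisor of a unary theta series. Modulo logarithms of units, its meromorphic part is
$$
\tc(0)+\sum_{ab\gg0}\phi(a,b)\,\sgn(\Nm a)\log\left|\frac{a_1}{b_1}\right|q^{ab},
$$
where $(a,b)$ runs over orbits of a group of units and $a\mapsto a_1$ is the first embedding. The constant $\tc(0)$ is given by Yoshida's invariant \cite{Yoshida}, which is the contribution of the first place to Shintani's formula \cite{Shintani77} for $L'(0,\chi)$ in terms of multiple gamma functions. The case $F=\Qb$ is the main theorem of \cite{Li}.

For the Eisenstein series attached to a quadratic CM extension $K/F$ with character $\chi$, we can also build a preimage from Green functions at CM points. Comparing the two constant terms yields, in Theorem \ref{thm:Yoshida}, the Chowla--Selberg formula
\begin{equation}\label{eq:CS}
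\pi\, p_K(\sigma,\sigma)^2\ \in\ \overline{\Qb}^\times\cdot\exp\left(\frac{\Xc(\chi)}{L(0,\chi)}\right)
\end{equation}
for a single embedding $\sigma$ of $K$. Here $p_K$ is Shimura's period symbol and $\Xc(\chi)$ is Yoshida's invariant at $\sigma|_F$. This is the case $[K:F]=2$ of Yoshida's conjecture \cite[Ch.~III, Conj.~3.9]{Yoshida}. The product of \eqref{eq:CS} over the $d$ places follows from the averaged Colmez conjecture, proved in \cite{AGHM, YZ}. To our knowledge, the individual factors were not known in general. Theorem \ref{thm:main} applies to characters of any order, but we relate the constant term to periods only for quadratic ones, so we do not obtain the full conjecture of Yoshida.

The construction starts from an idea of Charollois and Li \cite{CL}, which is to insert $\log t_1$ into Hecke's integral. This function jumps along a cycle of codimension one, which produces an error term. We remove it by embedding the cycle into a Hilbert modular variety, where it bounds, and integrating the Kudla--Millson form over a bounding chain (compare \cite{FK}). The chain has to be capped at the cusps, in the manner of Funke and Millson \cite{FM}. Section \ref{sec:special} evaluates the contribution of a cusp, and this is where the multiple gamma functions appear.

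\section{Theta Lift over a Totally Real Field}\label{sec:theta}
In this section, we recall Hecke's construction. Let $\Oc$ be the ring of integers of $F$ and $x\mapsto x_j$ the real embeddings. Operations on $F\otimes\Rb=\Rb^d$ are componentwise, and $\sgn(x)$ is the sign of the norm $\Nm(x)$. Fix $\lambda\in F$ that is negative at the first place and positive at the others. We will work modulo the $\Qb$-vector spaces
$$
\Lambda:=\sum_{\epsilon\in\Oc^\times}\Qb\log|\epsilon_1|\ \subset\ \Lc:=\{\log|\alpha|:\alpha\in\overline{\Qb}^\times\}.
$$
Congruences between Fourier series are meant coefficientwise.

For $\tau=u+iv\in\Hc^d$, put $q^\nu:=e^{2\pi i\,\tr(\nu\tau)}$. A function is \emph{modular of weight $k$} if it transforms with parallel weight $k$ under some congruence subgroup of $\SL_2(\Oc)$. Let $L_j:=-2iv_j\partial/\partial\overline{\tau}_j$, so that $\xi_jG=\overline{L_jG}$ in weight one. On a term $a(v)q^\nu$, it acts by applying $v_j\partial/\partial v_j$ to $a(v)$.

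Let $V$ be either $F^2$ with $Q(a,b)=ab$, or $F^3$ with $Q(a,b,r)=ab+r^2$. Denote by $\Sc(V)$ the $\Qb$-span of the characteristic functions of cosets of lattices. Let $\Dc$ be the component of $\{Z\in V\otimes\Rb: Q(Z)=-1\}$ that contains the points $Z_t:=(t,-1/t)$, resp.\ $(t,-1/t,0)$, for $t\in\Rb_+^d$. Pairing with $X\in V$ under the bilinear form gives a map
$$
y_X:\Dc\to\Rb^d,\qquad y_X(Z_t)=bt-a/t .
$$
On $\Rb^d$, consider the Gaussian form
$$
\mu_v:=\prod_j\sqrt{v_j}\,e^{-\pi v_jy_j^2}\;dy_1\wedge\dots\wedge dy_d,
$$
and let $\mu_{v,j}$ be its contraction with $\frac12y_j\partial/\partial y_j$. Then $v_j\partial_{v_j}\mu_v=d\mu_{v,j}$. For $\phi\in\Sc(V)$, the differential forms
\begin{equation}\label{eq:Theta}
\Theta:=\sum_{X\in V}\phi(X)q^{Q(X)}y_X^*\mu_v,\qquad
\Theta_j:=\sum_{X\in V}\phi(X)q^{Q(X)}y_X^*\mu_{v,j}
\end{equation}
on $\Dc$ therefore satisfy $L_j\Theta=d\Theta_j$. The form $\Theta$ is the theta kernel of Kudla and Millson \cite{KM}, and it is modular of weight $\frac12\dim V$.

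Now take $V=F^2$, so that $\Dc=\Rb_+^d$, oriented by $dt_1\wedge\dots\wedge dt_d$. For $\alpha\in F^\times$, put $\phi_\alpha(a,b):=\phi(a/\alpha,\alpha b)$. Let $U$ be a group of totally positive units of finite index that fixes $\phi$, and set
$$
T:=U\backslash\Rb^d_+,\qquad f(t):=2\log t_1,\qquad \phi':=\phi(\cdot,0),\qquad \phi'':=\phi(0,\cdot).
$$
The forms \eqref{eq:Theta} decay rapidly at both ends of $T$. For the terms with $ab=0$, this follows from Poisson summation, as the summands are odd in each variable. For $\nu\ne0$ and a $U$-invariant $\varphi\in\Sc(F)$, define
$$
c(\nu):=\sum_{\substack{(a,b)\bmod U\\ ab=\nu}}\phi(a,b)\,\sgn(a),\qquad
\zeta(\varphi):=2^{-d}\sum_{x\in F^\times/U}\frac{\varphi(x)\,\sgn(x)}{|\Nm x|^{s}}\bigg|_{s=0},
$$
and put $c(0):=\zeta(\phi')-\zeta(\phi'')$.

\begin{prop}\label{prop:Hecke}
We have
\begin{align*}
E(\tau)&:=\int_T\Theta=\zeta(\phi')+\zeta(\phi'')+\sum_{\nu\gg0}c(\nu)q^\nu,\\
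\vartheta(\tau)&:=-\int_Tdf\wedge\Theta_1=c(0)+\sum_{\nu/\lambda\gg0}c(\nu)e^{4\pi\nu_1v_1}q^\nu .
\end{align*}
\end{prop}

\begin{proof}
After unfolding, each integral is a product over the places. In one variable, put $y=bt-a/t$ and $z=bt+a/t$. If $ab\neq0$, then $\int\sqrt v e^{-\pi vy^2}dy$ is $\sgn(a)$ for $ab>0$ and $0$ otherwise. Since $y\,dt/t=dz$ and $y^2=z^2-4ab$, the integral $-\int\sqrt v\,ye^{-\pi vy^2}dt/t$ is $\sgn(a)e^{4\pi abv}$ for $ab<0$ and $0$ otherwise. If $b=0$, both integrals are $\frac12\sgn(a)$. If $a=0$, they are $\frac12\sgn(b)$ and $-\frac12\sgn(b)$. In these two cases one inserts $\Nm(t)^{\mp s}$ before unfolding.
\end{proof}

The function $E$ is Hecke's Eisenstein series of weight one. The function $\vartheta$ is the series $E$ of $\phi(a,\lambda b)$, evaluated at $(\lambda_1\overline\tau_1,\lambda_2\tau_2,\dots,\lambda_d\tau_d)$. Its non-holomorphic Eichler integral
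\begin{equation}\label{eq:star}
\vartheta^*(\tau):=c(0)\log v_1-\sum_{\nu/\lambda\gg0}c(\nu)\,\Gamma(0,4\pi|\nu_1|v_1)\,q^\nu
\end{equation}
satisfies $L_1\vartheta^*=\vartheta$ and $L_j\vartheta^*=0$ for $j>1$. By a \emph{harmonic lift} of $\vartheta$, we mean a modular function of weight one of the form
$$
\tvartheta=A/g+\vartheta^*,
$$
where $g\neq0$ is a holomorphic modular form of integral weight with rational Fourier coefficients, and $A=A(0)+\sum_{m\gg0}A(m)q^m$ is holomorphic and periodic on $\Hc^d$. Away from the zeros of $g$, it is annihilated by the weight one Laplacian in each variable.

\begin{rmk}\label{rmk:poles}
If $d>1$ and $c(0)\ne0$, then $A/g$ must have poles. Otherwise the zeroth Fourier coefficient of $\tvartheta$ would be $c(0)\log v_1$ plus a constant, which is not invariant under any group of units of finite index.
\end{rmk}

\section{Some Special Values}\label{sec:special}
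In this section, we introduce the numbers that make up the constant term, and express them as integrals near a cusp. Put
$$\gamma_0:=\log\pi-\frac{\Gamma'(1/2)}{\Gamma(1/2)}=\log4\pi-\Gamma'(1).$$

\subsection{Yoshida's Invariant}
A \emph{Shintani set} $\Zc$ is a set of representatives of $F^\times/U$ cut out by finitely many disjoint, relatively open simplicial cones, each generated by elements of $F^\times$ of one signature. For a $U$-invariant $\varphi\in\Sc(F)$, let
$$
Z(s_1,\dots,s_d):=2^{-d}\sum_{x\in\Zc}\varphi(x)\,\sgn(x)\prod_j|x_j|^{-s_j}.
$$
Shintani's method \cite{Shintani76} gives two facts, which hold for each cone separately. The function $Z(s,\dots,s)$ has a rational value at $s=0$. The function $(s_1+\dots+s_d)Z$ is holomorphic near the origin and vanishes there. (Indeed, $Z\prod_j\Gamma(s_j)$ is a sum of $d$ Mellin integrals, of which the $k$-th becomes holomorphic near $0$ after multiplication by $(s_1+\dots+s_d)\prod_{j\ne k}s_j$.) We define
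\begin{equation}\label{eq:X}
\Xc(\varphi):=-2^{-d}\sum_{x\in\Zc}\frac{\varphi(x)\,\sgn(x)\log|x_1|}{|\Nm x|^s}\bigg|_{s=0}.
\end{equation}

To study it, we use the smoothing of Cassou-Nogu\`es \cite{CN}. In each open orthant, fix a rational simplicial fan that is stable under the totally positive units and has finitely many orbits. Suppose that $\varphi_0\in\Sc(F)$ is periodic modulo an integral ideal $\bfr$ and supported in $\bfr^{-1}$. Scale the generators of the fans so that they lie in $\bfr$, and let $\pf$ be a prime ideal of odd prime norm $p$ that divides none of them. Write $\one_\pf$ for the characteristic function of $\mathrm{ord}_\pf>0$. The \emph{smoothing} of $\varphi_0$ is
\begin{equation}\label{eq:smooth}
\varphi=\varphi_0\cdot(1-p\one_\pf)=-\sum_{\psi\ne1}\varphi_0\psi,
\end{equation}
where $\psi$ runs over the additive characters of $\Oc/\pf$.

Let $\omega_1,\dots,\omega_k$ generate a cone of a fan, so that $\psi(\omega_i)\neq1$. Let $I(n,s)$ be a function of $n\in\Rb_{\ge0}^k$ that is entire in $s$ and satisfies
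\begin{equation}\label{eq:symbol}
\partial_n^\alpha I(n,s)\ll_\alpha|n|^{1-d\,\Re s-|\alpha|}\qquad(|n|\ge1),
\end{equation}
locally uniformly in $s$. Extend it by zero, and let $\nabla$ be the product of the $k$ backward difference operators. For $\Re s\gg0$, partial summation gives
\begin{equation}\label{eq:Abel}
\sum_{n\in\Zb^k}\psi(n\cdot\omega)I(n,s)=\prod_i(1-\psi(\omega_i))^{-l}\sum_{n\in\Zb^k}\psi(n\cdot\omega)\nabla^lI(n,s).
\end{equation}
Using the differences in the largest coordinate of $n$, we see that $\nabla^lI\ll|n|^{1-d\Re s-l}$. So \eqref{eq:Abel} continues the left side to an entire function.

\begin{prop}\label{prop:X}
The series in \eqref{eq:X} is holomorphic at $s=0$, and $\Xc(\varphi)$ is independent of $\Zc$ modulo $\Lambda$. For $\alpha\in F^\times$ and $\varphi_\alpha:=\varphi(\cdot/\alpha)$, we have
$$
\zeta(\varphi_\alpha)=\sgn(\alpha)\zeta(\varphi),\qquad
\Xc(\varphi_\alpha)\equiv\sgn(\alpha)\big(\Xc(\varphi)-\zeta(\varphi)\log|\alpha_1|\big)\pmod\Lambda .
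$$
The corresponding statements hold for the part of the sum in each orthant.
\end{prop}

\begin{proof}
We argue in one orthant. If $\Zc'$ is another Shintani set, the sets $\Zc\cap\epsilon^{-1}\Zc'$ for $\epsilon\in U$ are finite unions of rational cones, and almost all are empty. The two series differ by the sum of their Shintani zeta functions, weighted by $\log\epsilon_1$. This difference is holomorphic at $0$, with value in $\Lambda$.

The series is $\partial_{s_1}Z(s,\dots,s)$, so it has at most a simple pole at $0$. Its residue $R(\varphi)$ does not depend on $\Zc$, and hence $R(\varphi_\varpi)=R(\varphi)$ for $\varpi\gg0$. Choose $\pf=(\varpi)$ with $\varpi\gg0$ and $\varpi\equiv1\bmod\bfr^2$. The smoothing of $\varphi$ is then $\varphi-p\varphi_\varpi$, whose series is entire by \eqref{eq:Abel}. Thus $(1-p)R(\varphi)=0$. The two formulas now follow by using the Shintani set $\alpha\Zc$ for $\varphi_\alpha$.
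\end{proof}

\begin{rmk}\label{rmk:Barnes}
Let $e_j$ be the standard basis vectors, and put
$$
G_j:=\tfrac{d}{ds}Z(se_j)\big|_{s=0},\qquad V_{jk}:=\tfrac{d}{ds}Z(se_j+se_k)\big|_{s=0}-G_j-G_k .
$$
The number $G_j$ is a rational combination of derivatives at $0$ of Barnes zeta functions, that is, of logarithms of multiple gamma values. The homogeneous part of degree one of $Z$ is $\sum_jG_js_j+2\sum_{j<k}V_{jk}s_js_k/(s_1+\dots+s_d)$. Differentiating it gives
$$
\Xc(\varphi)=G_1+\frac2d\sum_{k>1}V_{1k}-\frac2{d^2}\sum_{j<k}V_{jk}.
$$
These are the terms $G+V$ of the invariant $X=G+W+V$ in \cite[Ch.~III]{Yoshida}. The remaining term $W$ is a rational multiple of the logarithm of a rational number. The dependence of $X$ on the choices was studied in \cite{Yoshida, Kashio}.
\end{rmk}

\subsection{An Integral at the Cusp}
Let $\varphi$ be as in \eqref{eq:smooth}, where $\varphi_0$ is $U$-invariant and $\varphi_0(0)=0$, and assume $U\equiv1\bmod\pf$. Consider the manifold
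$$
\Bc:=(\pf\bfr\rtimes U)\backslash\{(w,t)\in\Rb^d\times\Rb^d_+\}.
$$
It is a torus bundle over $T$, and we identify $T$ with the section $w=0$. Scaling $t$ by $\Rb_+$ has compact quotient. We call a chain \emph{conical} if it is the preimage of a piecewise smooth chain in this quotient. Unless stated otherwise, chains have coefficients in $\Lambda$. Let $e$ be the average over the translations of $w$ by $\bfr/\pf\bfr$. They act trivially on the homology of the fibers, so $1-e$ kills the rational homology of $\Bc$.

For a differential form $\mu$ on $\Rb^d$ with Schwartz coefficients, put
$$
\Ec(\mu):=\sum_{a\in F}\varphi(a)\,y_a^*\mu,\qquad y_a(w,t):=-(a+w)/t .
$$
Forms of this kind were used in \cite{BCG}. We have $e^*\Ec(\mu)=0$. As $\varphi$ has mean zero, $\Ec(\mu)$ decays rapidly for $\Nm t\to\infty$ by Poisson summation. It also decays rapidly for $\Nm t\to0$, away from the set
$$
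\Sigma:=\{(w,t):-w\in\mathrm{supp}\,\varphi_0\},
$$
which has codimension $d$ and is disjoint from the translates of $T$.

Let $\Fc\subset\Rb^d_+$ be a fundamental domain for $U$ that is a finite union of polyhedral cones. Viewed on $T$, the function $f|_\Fc$ jumps by elements of $\Lambda$. So there is a conical $(d-1)$-cycle $S$ on $T$ such that
\begin{equation}\label{eq:Stokes}
\int_\Fc f\,d\beta=-\int_Tdf\wedge\beta+\int_S\beta
\end{equation}
for all rapidly decreasing forms $\beta$. A \emph{cap} is a conical $d$-chain $C$ in $\Bc$ with $\partial C=(1-e)S$.

\begin{prop}\label{prop:cap}
Caps exist. Let $\mu^0$ be the Gaussian form with $v=(1,\dots,1)$. If a cap $C$ does not meet $\Sigma$, then
$$
\int_\Fc f\,\Ec(\mu^0)-\int_C\Ec(\mu^0)\equiv\gamma_0\zeta(\varphi)-2\Xc(\varphi)\pmod\Lambda .
$$
\end{prop}

\begin{proof}
\emph{Step 1: changing $\Fc$.} For another domain $\Fc'$, the difference $f|_\Fc-f|_{\Fc'}$ is a $\Lambda$-valued step function on $T$. It defines a conical chain $R$ with $\partial R=S-S'$. Replacing $(\Fc,C)$ by $(\Fc',C-(1-e)R)$ does not change the left side, for any form in place of $\mu^0$. So we may choose $\Fc$ freely.

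\emph{Step 2: a polyhedral cap.} Let $\Fc$ be a union of cones of the fan in $\Rb^d_+$. For a cone $\sigma$ of this fan, consider the rational chain complex $\mathcal C(\sigma)$ spanned by the cells $\Delta\times\sigma'$. Here $\sigma'$ is a non-zero face of $\sigma$, and $\Delta$ is an affine simplex in the torus $\Rb\sigma/(\Rb\sigma\cap\pf\bfr)$. Its homology is that of the torus. Each generator of $\sigma$ generates $\bfr/\pf\bfr$, so this group acts on the torus by translations, and $(1-e)\mathcal C(\sigma)$ is exact. By induction on $\dim\sigma$, we can choose $H\sigma\in(1-e)\mathcal C(\sigma)$, equivariantly for $U$, with $\partial H\sigma=(1-e)\sigma-H\partial\sigma$. Then $C_0:=HS$ is a cap. On each of its cells, both $w$ and $t$ lie in the span of a cone of dimension $d-1$.

\emph{Step 3: changing the form.} For $y$ in an open orthant, let $\zeta_y$ be the value at $s=0$ of $\sum\varphi(a)\sgn(a)|\Nm a|^{-s}$, summed over the $a\in F^\times/U$ with the signature of $-y$. For a $d$-form $\mu$, put
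$$
\kappa(\mu):=\int_\Fc f\,\Ec(\mu)-\int_C\Ec(\mu)+\int_{\Rb^d}\zeta_y\log(y_1^2)\,\mu .
$$
For $\mu^0$, the last term is $-\gamma_0\zeta(\varphi)$. We must show that $\kappa(\mu^0)\equiv-2\Xc(\varphi)$.

We claim that $\kappa(d\beta)=0$ if $\beta$ is a Schwartz form whose pullback to each coordinate hyperplane vanishes. By Stokes' theorem and \eqref{eq:Stokes}, the first two terms add up to $-\int_Tdf\wedge\Ec(\beta)$. After inserting $\Nm(t)^{-s}$ and unfolding, this becomes
$$
\sum_{a\in F^\times/U}\frac{\varphi(a)\sgn(a)}{|\Nm a|^s}\int_{-a\Rb^d_+}|\Nm y|^s\,d\log(y_1^2)\wedge\beta .
$$
The inner integral is holomorphic for $\Re s>-1$, and equals $-\int\log(y_1^2)\,d\beta$ at $s=0$. This proves the claim.

Choose a form $\mu^\iota$ of mass one with compact support in each open orthant $\iota$. By the claim, $\kappa(\mu^\iota)$ depends only on $\iota$. For a symmetric choice, $\mu^0-2^{-d}\sum_\iota\mu^\iota$ has mass zero, so it has a Schwartz primitive $\beta$. By averaging, we can make $\beta$ change sign under each coordinate reflection, and the claim applies to it. Hence $\kappa(\mu^0)=2^{-d}\sum_\iota\kappa(\mu^\iota)$. We will show for the orthant $y\ll0$ that
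\begin{equation}\label{eq:orthant}
\kappa(\mu^\iota)\equiv\sum_{a\in\Zc,\ a\gg0}\varphi(a)\log(a_1^2)\Nm(a)^{-s}\Big|_{s=0}\pmod\Lambda .
\end{equation}
The other orthants are treated in the same way, after changing the signs of some coordinates of $a$ and $w$ and using the corresponding fan. The change of orientation gives the factor $\sgn(a)$.

\emph{Step 4: changing the cap.} The span of a $(d-1)$-dimensional cone has an equation $\tr(\ell x)=0$ with $\ell\in F^\times$. Let $\rho$ be a smooth probability density supported in a ball around $e_1$. We take the ball so small that $\tr(\ell\eta t)$ has the sign of $\ell_1$ for all $\eta$ in the ball, all $t\in\overline\Fc$, and the finitely many $\ell$ that belong to cones in $\overline\Fc$. For small $\delta>0$, let
$$
\mu^{(\delta)}:=\delta^{-d}\rho(\eta)\,dy_1\wedge\dots\wedge dy_d,\qquad y=-(1+\delta\eta).
$$
If $y_a(w,t)=-(1+\delta\eta)$ at a point of $C_0$, with $\eta$ in the ball, then
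\begin{equation}\label{eq:miss}
\tr(\ell a)=\delta\,\tr(\ell\eta t)\neq0 .
\end{equation}
Since $\tr(\ell a)$ lies in a discrete subgroup of $\Qb$, this is impossible when $\delta|t|$ is small.

Write $(1-e)C-C_0=\partial W$ with $W$ conical, and let $W_h$ be the slice of $W$ at $\Nm t=h$. Let $\Sigma_y$ be the union of the submanifolds $y_a=y$, with weights $\varphi(a)$. For small $h$ and $y\in\mathrm{supp}\,\mu^{(\delta)}$, the part of $\partial W$ with $\Nm t\le h$ does not meet $\Sigma_y$. Stokes' theorem then gives
$$
\int_{C-C_0}\Ec(\mu^{(\delta)})=\pm\int_{W_h}\Ec(\mu^{(\delta)})=\pm\int_{\Rb^d}(W_h\cdot\Sigma_y)\,\mu^{(\delta)} .
$$
The intersection number lies in $\Lambda$, and it is independent of $y$ and $\delta$ by homotopy invariance. Since $\int\log(y_1^2)\mu^{(\delta)}\to0$, it remains to find the limit of
\begin{equation}\label{eq:limit}
\int_\Fc f\,\Ec(\mu^{(\delta)})-\int_{C_0}\Ec(\mu^{(\delta)})\qquad\text{as }\delta\to0 .
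\end{equation}

\emph{Step 5: the limit.} Consider one summand $\varphi_0\psi$ of $\varphi$ and one $d$-dimensional cell $\Delta\times\sigma$. The cones of $\Fc$ count as cells with $\Delta=\{0\}$. Let $\omega_1,\dots,\omega_k$ generate $\sigma$, and let $P$ be the parallelepiped they span. Insert $\Nm(t)^{-s}$, write $t=t'+n\cdot\omega$ with $t'\in P$, and shift $a$ by $n\cdot\omega$. The integral becomes $\sum_{n\ge0}\psi(n\cdot\omega)I_\delta(n,s)$, where
$$
I_\delta(n,s)=\sum_a\varphi_0(a)\psi(a)\int_{\Delta\times P}\frac{f(t)\rho(\eta)}{\Nm(t)^{s}}\bigwedge_j\frac{(1+\delta\eta_j)dt'_j-dw_j}{\delta t_j},
$$
and $\eta=(a+w-t')/(\delta t)$. For cells of $C_0$, the factor $f$ is omitted.

We claim that \eqref{eq:symbol} holds uniformly in $\delta$. We have $t_j\asymp|n|$ and $\partial\eta_j/\partial t_j=-\eta_j/t_j$, so each derivative in $n$ gains a factor $|n|^{-1}$. Let $r$ be the rank of the map $(w,t')\mapsto w-t'$ on the cell. The wedge product of the numerators is $\delta^{d-r}$ times a polynomial in $\delta$ and $\eta$. The integrand is supported where $|a+w-t'|\ll\delta|n|$, and the volumes of these sets add up to $O((\delta|n|)^r+(\delta|n|)^d)$. The claim follows from
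$$
\delta^{d-r}(\delta|n|)^{-d}\big((\delta|n|)^r+(\delta|n|)^d\big)=|n|^{r-d}+\delta^{d-r}\le2 .
$$

We may therefore put $s=0$ on the right side of \eqref{eq:Abel} and let $\delta\to0$ term by term. For a cell of $C_0$ and fixed $n$, the term $I_\delta(n,0)$ vanishes for small $\delta$ by \eqref{eq:miss}. For a cone of $\Fc$, it tends to $\sum\varphi_0(a)\psi(a)f(a+n\cdot\omega)$, summed over those $a$ for which $a-\delta e_1\in P$ for all small $\delta$. Finally, the totally positive $a$ with $a-\delta e_1\in\Fc$ for all small $\delta$ form the totally positive part of a Shintani set. (This is Colmez's perturbation, see \cite{CDG}.) Applying \eqref{eq:Abel} once more, we see that \eqref{eq:limit} tends to the right side of \eqref{eq:orthant}.
\end{proof}

\section{Harmonic Eisenstein Series}\label{sec:main}
In this section, we construct the harmonic lift. On $T$, we have $df\wedge\Theta_j=0$ for $j>1$. So \eqref{eq:Stokes} gives
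\begin{equation}\label{eq:error}
L_j\int_\Fc f\,\Theta=\delta_{1j}\,\vartheta+\int_S\Theta_j ,
\end{equation}
and the task is to remove the last term.

We first consider functions $\phi$ of a special shape. Let $\phi_0\in\Sc(F^2)$ vanish at $0$, be supported in $M^{-1}\Oc^2$ and be periodic modulo a positive integer $M$. Put $\bfr:=4M^2\Oc$. Choose $\pf=(\varpi)$ as in Section \ref{sec:special}, now with $\varpi\equiv1\bmod\bfr$ and $\Nm\varpi=-p$. This is possible because every narrow ray class contains infinitely many primes of degree one. Suppose that
\begin{equation}\label{eq:special}
\phi(a,b)=\phi_0(a,b)\Big(1-\frac p{p+1}\big(\one_\pf(a)+\one_\pf(b)\big)\Big).
\end{equation}
Then $\phi'$ and $\phi''$ have the form \eqref{eq:smooth}. For $r\in1+4\Oc$ with $r\equiv\pm1\bmod\pf$, put $\phi_\theta(r):=\pm1$, and let $\phi_\theta$ vanish elsewhere. The series $\theta:=\sum_r\phi_\theta(r)q^{r^2}$ is non-zero and has weight $\frac12$.

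Let $\Theta^V$ and $\Theta^V_j$ be the forms \eqref{eq:Theta} for $V=F^3$ and $\phi\otimes\phi_\theta$. They restrict to $\theta\Theta$ and $\theta\Theta_j$ on the points $Z_t$. The group $\SL_2(F)$ acts on $V$ by conjugating $\left(\begin{smallmatrix}-r&a\\b&r\end{smallmatrix}\right)$. The upper unipotent matrices act by
$$
n(w)(a,b,r)=(a+2rw-bw^2,\ b,\ r-bw).
$$
The principal congruence subgroup $\Gamma(\bfr)$ fixes $\phi_0\otimes\one_{1+4\Oc}$. Our forms descend to the Hilbert modular variety $Y:=\Gamma(\pf\bfr)\backslash\Dc$, on which $\mathsf G:=\Gamma(\bfr)/\Gamma(\pf\bfr)$ acts.

Assume that $U$ consists of squares of units congruent to $1$ modulo $\pf\bfr$. Then $(w,t)\mapsto n(-w)Z_t$ defines a map $\Bc\to Y$. In these coordinates,
\begin{equation}\label{eq:yr}
y_X=-(a+2rw)/t\qquad\text{for }X=(a,0,r).
\end{equation}
Since $\phi'$ has mean zero, $\Theta^V$ and $\Theta_j^V$ decay rapidly on $\Bc$ as $\Nm t\to\infty$. Exchanging $a$ with $b$ and $t$ with $1/t$ gives a second copy of $\Bc$ at the other end of $T$. Choose caps $C^+$ and $C^-$ of $S$ in the two copies. Let $C^+_\ast$ and $C^-_\ast$ be their parts with $\Nm t\ge1$ and $\Nm t\le1$ respectively.

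For $X$ in the support of $\phi_0\otimes\one_{1+4\Oc}$, the set $\Dc_X:=y_X^{-1}(0)$ is empty or has codimension $d$. Since $(a,b)\ne0$, it contains at most one point $Z_t$. After a generic translation of $\Fc$ and a generic perturbation of the caps, we may therefore assume that $S$ and $\partial C^\pm_\ast$ meet none of these countably many sets.

\begin{prop}\label{prop:chain}
There is a compact $d$-chain $W$ in $Y$, whose boundary meets no $\Dc_X$, such that the function
\begin{equation}\label{eq:G}
G:=\theta\int_\Fc f\,\Theta-\int_{W+C^+_\ast+C^-_\ast}\Theta^V
\end{equation}
satisfies $L_jG=\delta_{1j}\theta\vartheta$. The quotient $G/\theta$ is modular of weight one.
\end{prop}

\begin{proof}
Let $e_\pm\in\Qb[\mathsf G]$ be the averages over the upper and lower unipotent subgroups. We claim that they kill $\phi\otimes\phi_\theta$. This only concerns its factor at $\pf$, which is an odd function of $r\bmod\pf$. If $b\not\equiv0\bmod\pf$, then along an orbit of $n(w)$ the coordinate $r$ runs through $\Oc/\pf$, while $a\equiv(Q-r^2)/b$ is even in $r$. So the sum vanishes. If $b\equiv0$ and $r\not\equiv0$, then $a$ runs through $\Oc/\pf$, and the sum of $1-p\one_\pf(a)$ is zero. If $b\equiv r\equiv0$, all terms vanish. The case of $e_-$ is symmetric.

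The right ideal of $\Qb[\mathsf G]$ generated by $e_+$ and $e_-$ is generated by an idempotent $e_0$. It satisfies $(1-e_0)e_\pm=0$ and $e_0^*\Theta_j^V=0$, and it acts as $1$ on the trivial representation. Outside a compact set, the locally finite cycle $S-\partial C^+_\ast-\partial C^-_\ast$ agrees with $e_+S$ at one end and with $e_-S$ at the other. Hence
$$
R:=(1-e_0)(S-\partial C^+_\ast-\partial C^-_\ast)
$$
is a compact $(d-1)$-cycle. It meets no $\Dc_X$, as $\Gamma(\bfr)$ permutes these sets.

In degrees below $d$, the cohomology of $Y$ is spanned by forms invariant under $\SL_2(\Rb)^d$ (see \cite[Ch.~III, Thm.~6.3]{Freitag}). So $\mathsf G$ acts trivially on $H_{d-1}(Y,\Qb)$. Since $R=(1-e_0)R$, we get $R=\partial W$ for a compact chain $W$. By Stokes' theorem,
$$
L_j\int_{W+C_\ast^++C_\ast^-}\Theta^V=\int_{R+\partial C^+_\ast+\partial C^-_\ast}\Theta^V_j=\theta\int_S\Theta_j .
$$
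Together with \eqref{eq:error}, this proves the first claim. The second follows from the modularity of $\Theta$ and $\Theta^V$.
\end{proof}

We can now state the main result.

\begin{thm}\label{thm:main}
Let $F$ be any totally real field and $\phi\in\Sc(F^2)$. Then $\vartheta$ has a harmonic lift
$$
\tvartheta(\tau)=\frac{A(\tau)}{g(\tau)}+c(0)\log v_1-\sum_{\nu/\lambda\gg0}c(\nu)\Gamma(0,4\pi|\nu_1|v_1)q^\nu ,
$$
in which $g$ is the square of a unary theta series and
$$
A\equiv g\cdot\Big(\tc(0)+\sum_{\nu\gg0}\tc(\nu)q^\nu\Big)\pmod\Lambda .
$$
The coefficients, which are well defined modulo $\Lambda$, are
\begin{equation}\label{eq:tc}
\begin{split}
\tc(0)&:=c(0)\Big(\log\pi-\frac{\Gamma'(1/2)}{\Gamma(1/2)}\Big)-2\Xc(\phi')+2\Xc(\phi''),\\
\tc(\nu)&:=\sum_{\substack{(a,b)\bmod U\\ab=\nu}}\phi(a,b)\,\sgn(a)\log\left|\frac{a_1}{b_1}\right|.
\end{split}
\end{equation}
\end{thm}

\begin{proof}
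Shrinking $U$ multiplies $\vartheta$ and all $\tc(\nu)$ by the index, so we may do this freely. Let $\phi_1\in\Sc(F^2)$ and $\sgn(\alpha)=-1$. By Propositions \ref{prop:Hecke} and \ref{prop:X}, the function $\phi_1+(\phi_1)_\alpha$ has $\vartheta=0$. Its series $\sum\tc(\nu)q^\nu$ is congruent to $-\log\alpha_1^2$ times the holomorphic modular form $E$ of $\phi_1$. So we may modify $\phi$ by such functions. We first replace $\phi$ by $\phi_0:=\frac12(\phi-\phi_\alpha)$, which vanishes at $0$. Next we take $\phi_1=\phi_0\one_\pf(b)$, for which $(\phi_1)_\varpi=\phi_0\one_\pf(a)$. This reduces us to the case \eqref{eq:special}.

By Proposition \ref{prop:chain}, the function $A_0:=G-\theta\vartheta^*$ is holomorphic. We put $\tvartheta:=G/\theta$, $g:=\theta^2$ and $A:=\theta A_0$. The coefficient of $q^m$ in $A_0$ is independent of $v$. We compute it at $v=(h,\dots,h)$ in the limit $h\to\infty$. Let $\theta(m)$ be the $m$-th coefficient of $\theta$. By dominated convergence, that of $\theta\vartheta^*$ is $\theta(m)c(0)\log h+o(1)$. That of $G$ is a sum over the vectors $X=(a,b,r)$ with $Q(X)=m$, which we split into three parts.

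The first part consists of the terms with $ab\neq0$ on $\Fc$, those with $b\ne0$ on $C_\ast^+$, those with $a\neq0$ on $C_\ast^-$, and all terms on $W$. The positive definite majorant of $X$ is $2\,\tr(m)+|y_X|^2$. It is at least $|bt|^2$ on the first copy of $\Bc$, and at least $|a/t|^2$ on the second. So these terms converge absolutely. Only finitely many of them have $|y_X|\le1$ somewhere on a lift of the chain, and they do so on a compact set. As $h\to\infty$, the form $\mu_v$ concentrates at $y=0$. The integrals over $W$ and $C_\ast^\pm$ therefore tend to weighted intersection numbers with the $\Dc_X$, which lie in $\Lambda$. On $\Rb_+^d$, the map $y_X$ vanishes only if $ab\gg0$. The zero is then at $t=\sqrt{a/b}$, with local degree $\sgn(a)$ and $f(t)=\log|a_1/b_1|$. Modulo $\Lambda$, the limit of the first part is thus
$$
\sum_{m-r^2\gg0}\phi_\theta(r)\,\tc(m-r^2).
$$

The second part consists of the terms with $b=0$ on $\Fc$ and $C^+_\ast$, so that $r^2=m$. If $\phi_\theta(r)\neq0$, the map $\pi_r(w,t):=(2rw,t)$ of $\Bc$ fixes $T$ and commutes with $e$, because $2r$ is prime to $\pf$. Hence $\pi_rC^+$ is a cap. It avoids $\Sigma$ by \eqref{eq:yr} and our generic choices. After rescaling $t$ by $\sqrt h$, the contribution of $r$ is $\phi_\theta(r)$ times
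$$
\int_\Fc(f+\log h)\,\Ec(\mu^0)-\int_{\pi_rC^+\cap\{\Nm t\ge h^{-d/2}\}}\Ec(\mu^0),
$$
where $\Ec$ is formed with $\varphi=\phi'$. We have $\int_T\Ec(\mu^0)=\zeta(\phi')$ as in Proposition \ref{prop:Hecke}. By Proposition \ref{prop:cap}, the second part equals
$$
\theta(m)\big((\log h+\gamma_0)\zeta(\phi')-2\Xc(\phi')\big)+o(1),
$$
up to a fixed element of $\Lambda$.

The third part consists of the terms with $a=0$ on $\Fc$ and $C_\ast^-$. Exchanging $a$ with $b$ and $t$ with $1/t$ changes the signs of $y_X$ and $f$. Both the Gaussian form and the orientation of $T$ are multiplied by $(-1)^d$. So we get the negative of the previous expression, with $\phi''$ in place of $\phi'$.

In $G-\theta\vartheta^*$ the multiples of $\log h$ cancel, and all the limits vanish unless $m\gg0$. We are left with $A_0\equiv\theta\cdot\sum_\nu\tc(\nu)q^\nu$, as required.
\end{proof}

\begin{rmk}
For $F=\Qb$ we have $\Lambda=0$, so the congruence is an equality and there are no poles. If $\varphi$ is the characteristic function of $x+\Zb$ with $0<x<1$, then $\zeta(\varphi)=\frac12-x$ and $2\Xc(\varphi)=\log\Gamma(x)-\log\Gamma(1-x)$. The substitution $(a,b)=(x_1,-x_2/N)$ recovers the harmonic Eisenstein series of \cite{Li}, up to the holomorphic form $\log N\cdot E$.
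\end{rmk}

\section{CM Periods}
In this section, we interpret the constant term geometrically. Let $K/F$ be a quadratic CM extension with character $\chi$. We assume $d>1$, since for $d=1$ the result is the Chowla--Selberg formula. Take for $U$ the group of all totally positive units, let $\cf$ run over representatives of the narrow ideal classes of $F$, and put
$$
\Xc(\chi):=-\sum_\cf\ \sum_{\substack{x\in\Zc\cap\cf^{-1}\\x\gg0}}\frac{\chi(x\cf)\log x_1}{\Nm(x)^{s}}\bigg|_{s=0}.
$$
By Proposition \ref{prop:X}, this is independent of all choices modulo $\Lc$. By Remark \ref{rmk:Barnes}, it is congruent to Yoshida's sum $\sum_c\chi(c)X(c)$ over the ray classes modulo the conductor of $\chi$.

Consider the quaternion algebra $B:=K\oplus K\mathbf j$ with $\mathbf j^2=-\lambda$ and $\mathbf jx=\overline x\mathbf j$. The first place is its only split real place. Let $z_0\in\Hc$ be the fixed point of $K^\times$. On a Shimura curve of $B$ of small level, choose a local parameter $h$ at $[z_0,1]$ that is defined over $\overline\Qb$. View it as a function on $\Hc$, and put
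$$
\Omega:=|h'(z_0)|\,\Im z_0 .
$$
Up to algebraic factors, $\Omega$ does not depend on $h$ or on the level. It is the same at all points $[z_0,t]$, since Hecke translations are algebraic. Shimura's theorem on derivatives of arithmetic automorphic functions at CM points \cite[\S7]{Shimura79} says that $\Omega\in\overline\Qb^\times\pi\,p_K(\sigma,\sigma)^2$, where $\sigma:K\to\Cb$ lies above the first place.

Let $\Af$ be a fractional ideal of $K$ whose relative norm is generated by $n\gg0$, and set
$$
\theta_{\Af,n}:=\sum_{x\in\Af^{-1}}e^{4\pi\nu_1v_1}q^{\nu},\qquad \nu=\lambda nx\overline x .
$$
Let $\vartheta_{\Af,n}$ be the average of $\theta_{(t/\overline t)\Af,n}$ over finite ideles $t$ representing the ideal classes of $K$. We define Eichler integrals and harmonic lifts of these series as in Section \ref{sec:theta}. The following construction uses ideas from \cite{DL, Ehlen, ES}.

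\begin{prop}\label{prop:CM}
The series $\vartheta_{\Af,n}$ has a harmonic lift $A/g+\vartheta_{\Af,n}^*$ with $A\equiv(\gamma_0-2\log\Omega)\,g\pmod\Lc$.
\end{prop}

\begin{proof}
Equip $B$ with $Q:=n\cdot\mathrm{nrd}$ and the Schwartz function $\Phi(x+y\mathbf j):=\Phi_0(x)\one_{\Af^{-1}}(y)$, where $\Phi_0\in\Sc(K)$ vanishes at $0$. We extend it to the finite adeles. The group $\mathrm{GSpin}(B)$ consists of the pairs in $B^\times\times B^\times$ with equal norms. Let $\mathcal M$ be its Shimura surface of small level. It is compact, and \'etale over a product of two Shimura curves. On the component uniformized by $(z_1,z_2)\mapsto[(z_1,z_2),(t_1,t_2)]$, the special divisor of index $m\gg0$ and Kudla's Green function are
\begin{align*}
Z(m)&=\sum_{Q(X)=m}\Phi(t_1^{-1}Xt_2)\,\{z_1=Xz_2\},\\
\Xi(m,v)&=\sum_{Q(X)=m}\Phi(t_1^{-1}Xt_2)\,\Gamma(0,4\pi v_1R(X,z)).
\end{align*}
Here $-R(X,z)$ is the value of $Q$ on the projection of $X$ to the negative plane $z=(z_1,z_2)$ at the first place. For other $m$, we put $Z(m)=0$ and define $\Xi(m,v)$ by the same formula. We use two known facts.
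\begin{enumerate}
\item The current $dd^c\Xi(m,v)+\delta_{Z(m)}$ is a smooth form $\omega(m,v)$, and $\sum_m\omega(m,v)q^m$ is the Kudla--Millson theta series, which is modular of weight $2$ \cite{Kudla03, KM}.
\item The series $\sum_mZ(m)q^m$ is a holomorphic modular form of weight $2$ with values in $\mathrm{Pic}(\mathcal M)\otimes\Cb$ \cite{YZZ}.
\end{enumerate}
By (2), we can write $Z(m)=\sum_lf_l(m)D_l+\mathrm{div}\,\Psi_m$. Here the $f_l$ are finitely many modular forms of weight $2$ with rational coefficients, the $D_l$ are $\Qb$-divisors over $\overline\Qb$, and $\Psi_m\in\overline\Qb(\mathcal M)^\times\otimes\Qb$. We take $\Psi_m=1$ unless $m\gg0$.

Let $\mathfrak z$ be a $0$-cycle of degree zero on each component, and move the $D_l$ away from it. We claim that
$$
G:=-\sum_m\big(\Xi(m,v)+\log|\Psi_m|^2\big)(\mathfrak z)\,q^m
$$
is modular of weight $2$. Choose Green functions $\mathfrak g_l$ for the $D_l$, with curvature forms $\omega_l$. Hodge theory gives a continuous operator $\mathcal P$ from $(1,1)$-forms to functions such that $\mathcal Pdd^c\beta-\beta$ is locally constant for every smooth function $\beta$. We apply this to $\beta=\Xi(m,v)+\log|\Psi_m|^2-\sum_lf_l(m)\mathfrak g_l$ and obtain
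$$
-G=\Big(\mathcal P\sum_m\omega(m,v)q^m\Big)(\mathfrak z)+\sum_l(\mathfrak g_l-\mathcal P\omega_l)(\mathfrak z)\,f_l ,
$$
which proves the claim.

For finite ideles $t_1,t_2$ of $K$ of equal norm, let $[t_1,t_2]$ be the CM point with $z_1=z_2=z_0$. Its negative plane is spanned by $K\mathbf j$. We approach it along the algebraic curve $z_2=z_0$. The singular terms of $\Xi(m,v)$ are those with $X\in K$. For them $R(X,z)=m_1|z_1-z_0|^2/(4\Im z_1\Im z_0)$, and so
$$
-\Gamma(0,4\pi v_1R)=\log|h(z_1)|^2+\log v_1+\gamma_0-2\log\Omega+\log(m_1/4)+o(1).
$$
The multiples of $\log|h|^2$ cancel against $\log|\Psi_m|^2$, whose leading coefficient in $h$ is algebraic. The terms with $X\notin K$, together with the multiples of $\log v_1$, add up to a theta series of $K$ times the Eichler integral of a theta series of $K\mathbf j$.

Now let $s$ be a finite idele of $K$ of relative norm one, and let $\mathfrak z$ be the average of $[ts,t]-[t,t]$ over the ideal classes $t$. The two points lie on the same component by strong approximation. We have
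$$
\Phi\big((ts)^{-1}(x+y\mathbf j)t\big)=\Phi_0(x/s)\,\one_{\Af^{-1}}\big(y\overline t/(ts)\big).
$$
By Hilbert's Theorem 90, the average over $t$ absorbs $s$ in the second factor. Therefore $G=A+g\,\vartheta^*_{\Af,n}$ with $A\equiv(\gamma_0-2\log\Omega)g\bmod\Lc$, where
$$
g:=\sum_{x\in K}\big(\Phi_0(x/s)-\Phi_0(x)\big)q^{nx\overline x}.
$$
The norm one elements of $K$ are discrete in the finite ideles. Take $s\notin K$, and let $\Phi_0$ be the characteristic function of a small neighborhood of $1$. Then the coefficient of $q^n$ in $g$ is $-1$, so $g\neq0$.
\end{proof}

\begin{thm}\label{thm:Yoshida}
For every quadratic CM extension $K/F$, we have
$$
\log\Omega\equiv\frac{\Xc(\chi)}{L(0,\chi)}\pmod\Lc .
$$
Consequently \eqref{eq:CS} holds, which is Yoshida's conjecture for $K/F$.
\end{thm}

\begin{proof}
The function $a\mapsto\sgn(a)\chi(a\cf)$ on $\cf^{-1}\setminus\{0\}$ extends to a periodic function $\chi_\cf$ on $\cf^{-1}$. Extend it by zero to $F$, and take
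$$
\phi(a,b):=\sum_\cf\chi_\cf(a)\,\one_{\lambda\cf}(b).
$$
For $a\bmod U$ of any fixed signature, the ideals $a\cf$ run once through the integral ideals of $F$. Hence $c(\nu)=2^d\sum_{\mathfrak a\mid(\nu/\lambda)}\chi(\mathfrak a)$, which is $2^d$ times the number of integral ideals of $K$ of relative norm $(\nu/\lambda)$. Let $w_K$ be the number of roots of unity in $K$. It follows that
\begin{equation}\label{eq:SW}
\vartheta=\frac{2^d}{w_K}\sum_{(\Af,n)}\theta_{\Af,n}=\frac{2^d}{w_K}\sum_{(\Af,n)}\vartheta_{\Af,n},
\end{equation}
where the sums run over the finitely many pairs modulo $(\Af,n)\sim(x\Af,x\overline xn)$. The constant terms agree as well, because both sides obey the same transformation law and no non-zero constant does.

In the same way, Proposition \ref{prop:X} gives $\zeta(\phi')=L(0,\chi)\ne0$ and $\Xc(\phi')\equiv\Xc(\chi)\bmod\Lc$. If $\chi$ is ramified at a finite prime, then $\phi''=0$. Otherwise $\chi_\cf(0)=\chi(\cf)$, and $\sgn(\lambda)=-1$ gives $\zeta(\phi'')=-L(0,\chi)$ and $\Xc(\phi'')\equiv-\Xc(\chi)$. In both cases $c(0)$ is a non-zero rational number.

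Since $\tc(\nu)\in\Lc$ for $\nu\gg0$, Theorem \ref{thm:main} gives a harmonic lift $A_1/g_1+\vartheta^*$ with $A_1\equiv\kappa_1g_1\bmod\Lc$. Proposition \ref{prop:CM} and \eqref{eq:SW} give another one with $A_2\equiv\kappa_2g_2\bmod\Lc$. The constants are
$$
\kappa_1=c(0)\Big(\gamma_0-\frac{2\Xc(\chi)}{L(0,\chi)}\Big),\qquad\kappa_2=c(0)(\gamma_0-2\log\Omega).
$$
Let $k$ be the weight of $g_1g_2$. Then $g_2A_1-g_1A_2$ is a holomorphic modular form of weight $k+1$, and it is congruent to $(\kappa_1-\kappa_2)g_1g_2$.

Hilbert modular forms of parallel weight $k+1$ are spanned by those with rational Fourier coefficients \cite[\S1]{Shimura78}. So applying a $\Qb$-linear map $\ell:\Cb\to\Qb$ to the coefficients preserves modularity. If $\ell$ kills $\Lc$, we find that $\ell(\kappa_1-\kappa_2)g_1g_2$ is modular both of weight $k$ and of weight $k+1$, and hence is zero. This holds for every such $\ell$, so $\kappa_1-\kappa_2\in\Lc$.
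\end{proof}

\end{document}
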